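\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{principle}[theorem]{Principle}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title[Moving spheres for mean curvature flow]{Moving spheres for mean curvature flow and the symmetry of collapsed ancient solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

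\begin{abstract}
We prove that an embedded ancient mean curvature flow in $\RR^{n+1}$ whose tangent flows at $-\infty$ are hyperplanes of multiplicity two has a hyperplane of symmetry, and is a graph on each side of it. Nothing is assumed about convexity, curvature, topology, the number of ends, or the rate of convergence. The theorem also applies to singular limits of smooth flows, and shows that they are smooth away from the mirror.

The proof rests on a local estimate that does not depend on curvature. Its main ingredient is a new maximum principle for the centers of the inversions of a fixed radius that exchange two points of the flow. As applications, we show that all embedded ancient flows in a slab with entropy less than three, and all embedded shrinkers near a double plane, are reflection symmetric.
\end{abstract}

\maketitle

\section{Introduction}

To run Alexandrov's moving plane method \cite{Alexandrov} on a noncompact hypersurface, one has to rule out contact at infinity. This is usually done with an asymptotic expansion. Schoen's characterization of the catenoid \cite{Schoen} starts from the expansion of two graphical ends. Haslhofer, Hershkovits and White \cite{HHW} extended that theorem to varifolds, and with Choi \cite{CHHW} they treated ancient flows asymptotic to a neck. They showed that the method can produce smoothness along with symmetry. In these results, however, the solution is first shown to be smooth and almost symmetric near infinity, with a rate.

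No such description is available if one only knows that the blowdown is a plane of multiplicity two. The two sheets may be joined by infinitely many necks and folds, of all sizes and arbitrarily far out, and under mean curvature flow these may travel at any speed. We show that the method can do without it:

\begin{principle}
If a solution is a double plane at infinity in the sense of measures, then it is reflection symmetric, and smooth away from the mirror.
\end{principle}

\subsection{Symmetry results for ancient flows}

Throughout, $n\ge2$, and smooth flows are properly embedded. A Brakke flow on $(-\infty,T)$ is a \emph{limit of smooth flows} if it is the weak limit of smooth flows whose domains exhaust $\RR^{n+1}\times(-\infty,T)$. This class contains all smooth ancient flows, and all blowup limits of a closed embedded flow up to its first singular time.

\begin{theorem}[Symmetry of collapsed ancient flows]\label{thm_main}
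Let $\MM$ be an ancient flow in $\RR^{n+1}$ with finite entropy that is smooth, or is a limit of smooth flows. Suppose that every tangent flow of $\MM$ at $-\infty$ is a hyperplane of multiplicity two. Then there is a hyperplane $\Pi$ such that
\begin{enumerate}[\upshape (i)]
\item $\MM$ is invariant under reflection in $\Pi$,
\item on each side of $\Pi$ the flow is smooth, has multiplicity one, and is at each time a graph over an open subset of $\Pi$,
\item the tangent flow at $-\infty$ is unique, and is parallel to $\Pi$.
\end{enumerate}
\end{theorem}

The theorem covers catenoids and their products with Euclidean factors, the eternal flows of Mramor--Payne \cite{MP}, and the ancient pancakes, translators and polyhedral solutions studied by Bourni--Langford--Tinaglia \cite{BLT}. In particular, rotational symmetry cannot be expected. Costa's surface shows that the theorem fails in multiplicity three.

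\begin{corollary}[Flows in a slab]\label{cor_slab}
A smooth ancient flow in $\RR^{n+1}$ that lies in a slab and has entropy less than three is symmetric about a hyperplane parallel to the slab, and is a graph on each side of it.
\end{corollary}

\begin{corollary}[Shrinkers near a double plane]\label{cor_shrinker}
Let $\Sigma_j\subset\RR^{n+1}$ be smooth properly embedded shrinkers with bounded entropy that converge as measures to a hyperplane of multiplicity two. Then for large $j$ the shrinker $\Sigma_j$ is symmetric about a hyperplane, and is a graph on each side of it.
\end{corollary}

Earlier results of this kind rely on convexity, on topological assumptions, or on low dimension. Reflection symmetry of convex ancient solutions in a slab of $\RR^3$ was proved in \cite{BLT}. Translators in a slab of $\RR^3$ with entropy less than three were classified by Chini \cite{Chini} in the simply connected case, and by Gama--Mart\'in--M\o ller \cite{GMM} in the case of finite genus. For curves, see Choi--Seo--Su--Zhao \cite{CSSZ}. In the static case, \cite[Theorem 1.3]{HHW} assumes that there are at least two ends. For minimal surfaces in $\RR^3$, Bi \cite{Bi} recently dispensed with this assumption in the course of proving the Scherk uniqueness conjecture. His reflection argument uses large circles over which the surface consists of two smooth graphs. We do not need any such neck-free barrier.

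Two limitations should be noted. Our hypothesis concerns every tangent flow at $-\infty$, although the plane may a priori depend on the sequence of scales. Also, we do not treat Brakke flows that cannot be approximated by smooth ones.

\subsection{Local results}

Theorem \ref{thm_main} comes from an estimate that plays the role of $\eps$-regularity in multiplicity two. Small catenoids show that a flow near a double plane satisfies no curvature estimate. For stationary varifolds, Becker-Kahn--Minter--Wickramasekera \cite{BKMW} obtain regularity under a condition that excludes necks. We allow all necks, and prove a $C^{1,1/2}$-estimate for the midpoints between the sheets. Write $P_r=B_r\times(-r^2,0)$. Closeness to a double plane is meant in a weak sense; see Definition \ref{def_close}.

\begin{theorem}[Local symmetry]\label{thm_local}
There are constants $\eps>0$ and $C<\infty$, depending only on $n$, with the following property. Let $0\le r_0<1$, and let $\{M_t\}$ be a smooth flow in $P_1$ that is $\eps$-close to some double plane in $P_r$ for every $r\in(r_0,1]$. Then there is a hyperplane $\Pi$ such that for all $r\in(r_0,1]$ and $t\in(-r^2,0)$:
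\begin{enumerate}[\upshape (a)]
\item if $p\ne q$ lie in $M_t\cap B_r$ and $p-q$ makes the angle $\psi$ with the normal of $\Pi$, then
\[
\dist\big(\tfrac12(p+q),\Pi\big)\le Cr\,(r^{1/2}+\sin\psi);
\]
\item the mirror image of $M_t\cap B_{r/2}$ lies within distance $Cr^{3/2}$ of $M_t$.
\end{enumerate}
\end{theorem}

Bamler--Kleiner \cite{BK} proved that singularities of higher multiplicity do not occur in $\RR^3$. We do not exclude them in higher dimensions, but we can show that a double plane cannot rotate:

\begin{corollary}\label{cor_unique}
If every tangent flow at a point of the first singular time of a closed embedded flow is a hyperplane of multiplicity two, then the tangent flow at that point is unique.
\end{corollary}

\subsection{Moving spheres for mean curvature flow}

To localize the moving plane method one would like to bend the mirror. Inversions in spheres have been used for conformally invariant equations \cite{LiZhu} and for surfaces of constant mean curvature \cite{McCuan}, but they do not preserve mean curvature flow. We get around this by considering all inversions of a given radius at once.

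A \emph{chord} at time $t$ is a triple $(X,e,d)$, with $e$ a unit vector and $d\ge0$, such that both endpoints $X\pm de$ lie on $M_t$. If $d=0$, we require $e$ to be tangent to $M_t$ at $X$, and call the chord \emph{degenerate}. Given $R>0$, the \emph{center} of the chord is
\begin{equation}\label{eq_center}
c_R=X+\rho e,\qquad \rho=\sqrt{R^2+d^2}.
\end{equation}
The inversion in the sphere of radius $R$ about $c_R$ exchanges the endpoints. The next theorem says, roughly, that the set of all centers obeys the avoidance principle for barriers whose curvature is small compared with $1/R$.

\begin{theorem}[Maximum principle for centers]\label{thm_max}
Let $\{M_t\}$ be a smooth flow, let $R>0$, and let $F(c,t)$ be a smooth function. Let $Z$ be a relatively open set, with compact closure, of chords at times $t\le t_0$. Suppose that the maximum of $F(c_R,t)$ over $\overline Z$ is attained only at chords in $Z$ with time $t_0$ and center $c_0$, and that $\omega=\nabla F(c_0,t_0)\ne0$. Then for one of the maximizing chords, and for some unit vector $v\perp\omega$, we have at $(c_0,t_0)$
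\begin{equation}\label{eq_max}
\partial_tF\ \ge\ \tr_{\omega^\perp}D^2F+\sigma\Big(\frac{\omega\cdot e}{\rho}-D^2F(v,v)\Big),
\qquad
\sigma=\frac{R^2\sin^2\vartheta}{R^2\sin^2\vartheta+d^2}.
\end{equation}
Here $\vartheta$ is the angle between $\omega$ and $e$, and the denominator is not zero.
\end{theorem}

The curvature of $M_t$ does not appear in \eqref{eq_max}. The inequality is sharp: the centers of a shrinking sphere of radius $r(t)$ form the shrinking sphere of radius $\sqrt{r(t)^2+R^2}$. The proof is a two-point computation in the tradition of \cite{Andrews,Brendle}.

\medskip

\noindent\textbf{Description of the method.} We measure asymmetry by the heights of the midpoints of almost vertical chords, as with the Alexandrov function of Korevaar--Kusner--Solomon \cite{KKS}. Suppose the asymmetry is $\delta$, which may be far smaller than the distance between the sheets. We first apply Theorem \ref{thm_max} with a variable radius, to control the tilted chords. We then apply it with a fixed radius somewhat smaller than $1/\delta$. This shows that the highest midpoints form an approximate subsolution of the heat equation, also across the necks, and that the lowest midpoints form an approximate supersolution. Since the multiplicity is two, these agree on most of spacetime. Hence all midpoints lie close to a single smooth graph, and the asymmetry decays at smaller scales. The use of paraboloids to pass from pointwise to integral information is inspired by Savin \cite{Savin}.

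\medskip

Section \ref{sec_prelim} contains notation and standard facts. Theorem \ref{thm_max} is proved in Section \ref{sec_max}, the local results in Section \ref{sec_local}, and the results on ancient flows in Section \ref{sec_ancient}.

\section{Preliminaries and notation}\label{sec_prelim}

We write points of $\RR^{n+1}$ as $(x,z)\in\RR^n\times\RR$, and $\pi(x,z)=x$. Open balls in $\RR^{n+1}$ and $\RR^n$ are denoted by $B_r$ and $D_r$. The area measure of $M_t$ is $\mu_t$, and $\nu\in[0,1]$ is the absolute value of the vertical component of its unit normal. Constants $C$ depend only on $n$. The spacetime track of a smooth flow is properly embedded in its domain. Thus the chords with endpoints in a compact part of the domain form a compact set.

We use the following standard facts.
\begin{enumerate}[(F1)]
\item Integral Brakke flows with locally bounded area subconverge to an integral Brakke flow. The measures converge at every time, and at almost every time a further subsequence converges as varifolds. The mean curvature of the limit is perpendicular to its tangent planes \cite{Brakke,Ilmanen}. By the local area estimate, it suffices to bound the area in spacetime.
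\item If points in the supports of these flows converge to a point $Y$ of spacetime, then the limit has Gaussian density at least one at $Y$. This follows from the monotonicity formula \cite{Huisken}, and also applies at the final time.
\item If smooth flows converge to a static plane of multiplicity one in a backward neighborhood of $Y$, then the convergence is smooth near $Y$, up to and including the time of $Y$ \cite{White}.
\item A positive lower bound for $\nu$ on a smooth flow in an open subset of spacetime gives interior bounds for the curvature and all its derivatives \cite{EH}.
\item If $g$ has bounded variation in a ball, then outside a null set we have $|g(y)-g(y')|\le C|y-y'|\,(\mathbf M(y)+\mathbf M(y'))$, where $\mathbf M$ is the maximal function of $|Dg|$; see \cite[Section 5.3]{AFP}.
\end{enumerate}

We also need a form of Allard's strong constancy lemma \cite{Allard}.

\begin{lemma}[constancy]\label{lem_allard}
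Suppose that nonnegative integrable functions $N_j$ on a ball converge as measures to a constant $N$, and that $|\int N_j\Div\xi|\le o(1)\|\xi\|_{C^1}$ for all compactly supported vector fields $\xi$. Then $N_j\to N$ in $L^1_{\mathrm{loc}}$.
\end{lemma}

\begin{proof}
We have $\nabla N_j=\Div E_j+g_j$ for measures $E_j,g_j$ whose mass tends to zero. Let $\chi$ be a cutoff function, and recover $\chi(N_j-N)$ from its gradient by the Newtonian potential. It is the sum of a singular integral of $\chi E_j$ and a potential of order one of compactly supported measures that tend weakly to zero. The first term tends to zero in measure by the weak $(1,1)$ estimate. The second tends to zero in $L^1_{\mathrm{loc}}$ by compactness. So $N_j\to N$ locally in measure. Since $N_j\ge0$ and $\int\chi N_j\to\int\chi N$, the assertion follows.
\end{proof}

\begin{definition}[closeness]\label{def_close}
Let $\Pi'$ be a hyperplane through the origin. A flow is \emph{$\eps$-close to the double plane $\Pi'$ in $P_1$} if its support in $P_1$ lies in the slab $\{\dist(\cdot,\Pi')\le\eps\}$ and
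\[
\int_{-1}^0\mathrm{dev}(t)\,dt\le\eps,\qquad\text{where}\quad
\mathrm{dev}(t)=\sup_f\Big|\int f\,d\mu_t-2\int_{\Pi'}f\,\Big|.
\]
The supremum is over all $1$-Lipschitz functions supported in $B_1$. Closeness in $P_r$ is defined by parabolic rescaling.
\end{definition}

\begin{definition}[almost symmetry]\label{def_sym}
Fix $\gamma=1/(100n)$. A smooth flow is \emph{$\delta$-symmetric about a hyperplane $\Pi$ in $P_r$} if every chord with endpoints in $P_r$ satisfies
\begin{equation}\label{eq_sym}
\dist(X,\Pi)\le r\,(\delta+\gamma\sin\psi),
\end{equation}
where $\psi$ is the angle between $e$ and the normal of $\Pi$.
\end{definition}

A flow that is $\eps$-close to a double plane is trivially $\eps$-symmetric about it.

\section{Maximum principle for centers}\label{sec_max}

In this section we prove Theorem \ref{thm_max}. Nondegenerate chords correspond to interior touching in the classical method. Degenerate chords correspond to the case that is usually handled by the Hopf lemma.

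\begin{proof}[Proof of Theorem \ref{thm_max}]
Suppose that a smooth function $G(p,q,t)$, restricted to $p,q\in M_t$, has a local maximum at $(p,q,t)$ among times at most $t$. Let $\tau_i$ and $\tau_i'$ be orthonormal bases of $T_pM_t$ and $T_qM_t$. Following $p$ and $q$ along the flow gives $\partial_tG+\nabla_pG\cdot\HH(p)+\nabla_qG\cdot\HH(q)\ge0$. The second derivative of $G$ along the pair of geodesics with velocities $(\tau_i,\tau_i')$ is nonpositive. Summing over $i$ and subtracting, we get
\begin{equation}\label{eq_twopoint}
\partial_tG\ge\sum_{i=1}^nD^2G\big((\tau_i,\tau_i'),(\tau_i,\tau_i')\big),
\end{equation}
where $D^2G$ is the Euclidean Hessian in $(p,q)$.

Now let $p=X+de$ and $q=X-de$ with $d>0$, and let $G=F(c_R,t)$. Put $\lambda=\rho/d>1$. Subscripts $\parallel$ and $\perp$ denote components parallel and perpendicular to $e$. If $p$ and $q$ move with constant velocities $a+b$ and $a-b$, then differentiating \eqref{eq_center} gives
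\begin{align}
\dot c&=a+\lambda^{-1}b_\parallel+\lambda b_\perp,\label{eq_first}\\
\ddot c&=\frac{R^2}{\rho^3}(b\cdot e)^2\,e-\frac{R^2}{\rho d^2}\Big(|b_\perp|^2e+2(b\cdot e)\,b_\perp\Big).\label{eq_second}
\end{align}
The corresponding second derivative of $G$ is $D^2F(\dot c,\dot c)+\omega\cdot\ddot c$, where $\omega=\nabla F(c_R,t)$. By \eqref{eq_first},
\begin{equation}\label{eq_grad}
\nabla_pG=\frac{\lambda+1}2\big(\omega_\perp+\lambda^{-1}\omega_\parallel\big),\qquad
\nabla_qG=-\frac{\lambda-1}2\big(\omega_\perp-\lambda^{-1}\omega_\parallel\big).
\end{equation}

\emph{Case 1: some maximizing chord is nondegenerate.} The vectors \eqref{eq_grad} are nonzero and normal to $M_{t_0}$. Hence the reflection along $e$ maps $T_pM_{t_0}$ to $T_qM_{t_0}$. Choose $\tau_1,\dots,\tau_{n-1}$ perpendicular to both $e$ and $\omega$, write $\tau_n=a+\beta e$ with $a\perp e$, and let $\tau_i'$ be the mirror images. By \eqref{eq_grad},
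\[
\beta^2=\frac{|\omega_\perp|^2}{|\omega_\perp|^2+\lambda^{-2}|\omega_\parallel|^2}=\frac{\rho^2}{R^2}\,\sigma .
\]
For $i<n$ we get $\dot c=\tau_i$ and $\ddot c=0$. For $i=n$ we get $\dot c=a+\lambda^{-1}\beta e$ and $\ddot c=\sigma e/\rho$. This last $\dot c$ is perpendicular to $\omega,\tau_1,\dots,\tau_{n-1}$, and $|\dot c|^2=1-\sigma$. Thus \eqref{eq_twopoint} is exactly \eqref{eq_max}, with $v=\dot c/|\dot c|$.

\emph{Case 2: all maximizing chords are degenerate.} Let $(X,e,0)$ be one of them, and let $g$ be the geodesic of $M_{t_0}$ with $g(0)=X$ and $g'(0)=e$. Differentiating along the chords $(g(s),g'(s),0)$ gives $\omega\cdot e+R\,\omega_\perp\cdot g''(0)=0$. Since $\omega\ne0$, it follows that $\omega_\perp\neq0$. In particular $\sigma=1$.

For small $\eta>0$, take a chord that maximizes $F(c_R,t)+\eta d$ over $\overline Z$. Along a sequence $\eta\to0$ these chords converge to a maximizing chord for $F$. So they lie in $Z$, they have $d\to0$, and $|\omega_\perp|$ stays bounded away from zero. They are nondegenerate. Indeed, replacing a degenerate chord by the chord from $g(-s)$ to $g(s)$ moves the center by $O(s^2)$ and increases $d$ by $s+O(s^3)$.

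Let $u=\omega_\perp/|\omega_\perp|$. The term $\eta d$ adds $\eta e/2$ and $-\eta e/2$ to the two gradients in \eqref{eq_grad}. So the normals at $p$ and $q$ are parallel to $u+k_+e$ and $u-k_-e$, where
\[
k_\pm=\frac1{|\omega_\perp|}\Big(\frac{\omega\cdot e}\lambda\pm\frac{\eta}{\lambda\pm1}\Big).
\]
Note that $k_\pm=O(d)$ and $0<k_+-k_-=O(\eta d)$. For $i<n$ take $\tau_i=\tau_i'$ perpendicular to $e$ and $u$, and let
\[
\tau_n=\frac{e-k_+u}{\sqrt{1+k_+^2}},\qquad \tau_n'=-\frac{e+k_-u}{\sqrt{1+k_-^2}} .
\]
For this last pair we have $a=O(d)$, $b\cdot e\to1$, and $b_\perp=-\kappa u$ with $0<\kappa=O(\eta d)$. By \eqref{eq_first}, $\dot c\to0$. In \eqref{eq_second}, the term containing $|b_\perp|^2$ is $O(\eta^2)$, and the last term is a positive multiple of $u$. Therefore
\[
\omega\cdot\ddot c\ge\frac{\omega\cdot e}R-o(1).
\]
Finally, $d$ is a convex function of $(p,q)$. Applying \eqref{eq_twopoint} to $G+\eta d$ and letting $\eta\to0$, we obtain
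\[
\partial_tF\ge\sum_{i<n}D^2F(\tau_i,\tau_i)+\frac{\omega\cdot e}R .
\]
This is \eqref{eq_max} with $\sigma=1$, where $v$ is perpendicular to $\omega,\tau_1,\dots,\tau_{n-1}$.
\end{proof}

\section{Moving spheres near a double plane}\label{sec_local}

In this section we prove Theorem \ref{thm_local} and Corollary \ref{cor_unique}. The main step is the following.

\begin{proposition}[improvement of symmetry]\label{prop_improve}
There are $\eps,\theta\in(0,1)$ and $C<\infty$, depending only on $n$, with the following property. Suppose that a smooth flow is $\eps$-close to a double plane in $P_1$, and is $\delta$-symmetric about $\Pi$ in $P_1$, where $0<\delta\le\eps$. Then it is $\theta^{1/2}\delta$-symmetric in $P_\theta$ about a hyperplane $\widetilde\Pi$. The angle between $\widetilde\Pi$ and $\Pi$, and their distance within $B_1$, are at most $C\delta$.
\end{proposition}

We first draw three consequences from multiplicity two. In Lemmas \ref{lem_two} and \ref{lem_good}, $\MM^j$ is a sequence of smooth flows that are $\eps_j$-close to the double plane $\{z=0\}$ in $P_1$, with $\eps_j\to0$. We denote by $N_j(y,t)$ the number of points of $M^j_t$ over $y$.

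\begin{lemma}[two points on most lines]\label{lem_two}
The measures
\[
\varpi_j=|N_j-2|\,dy\,dt+\pi_\#\big((1-\nu)\mu^j_t\big)\,dt
\]
satisfy $\varpi_j\big(D_{3/4}\times(-3/4,0)\big)\to0$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence, so assume that $\mathrm{dev}_j(t)\to0$ for almost every $t$. Let $\chi=\chi(x)$ be a cutoff function. Recall that
\[
\frac d{dt}\int f\,d\mu_t=\int\big(\nabla f\cdot\HH-f|\HH|^2\big)\,d\mu_t
=-\int\big(\Div_{M_t}\nabla f+f|\HH|^2\big)\,d\mu_t .
\]
For $f=\chi^2z^2$ we have $\Div_{M_t}\nabla f\ge\chi^2(1-\nu^2)-O(\eps_j^2)$. Hence the spacetime integral of $1-\nu^2$ tends to zero locally, up to $t=0$. For $f=\chi^2$ we have
\[
|\nabla f\cdot\HH|\le\tfrac12\chi^2|\HH|^2+2|\nabla\chi|^2(1-\nu^2).
\]
Hence $\iint\chi^2|\HH|^2\to0$ between any two times at which $\mathrm{dev}_j\to0$. Along a further subsequence, for almost every $t$, the integrals of $1-\nu^2$ and $|\HH|$ over $M^j_t$ thus tend to zero locally.

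Fix such a time. By the area formula, $N_j\,dy=\pi_\#(\nu\mu^j_t)$, so $N_j\to2$ as measures. For a horizontal vector field $\xi(x)$ we have $|\nu\Div\xi-\Div_{M_t}\xi|\le C(1-\nu^2)|D\xi|$. The first variation formula therefore gives $|\int N_j\Div\xi|\le o(1)\|\xi\|_{C^1}$. By Lemma \ref{lem_allard}, $\int_{D_{3/4}}|N_j-2|\,dy\to0$. These integrals are bounded by $C(1+\mathrm{dev}_j(t))$, so we may integrate in $t$.
\end{proof}

\begin{corollary}[position of the mirror, parity]\label{cor_parity}
For every $\eta>0$ there is an $\eps>0$ with the following property. Suppose that a smooth flow is $\eps$-close to the double plane $\Pi'$ and $\eps$-symmetric about $\Pi$ in $P_1$. Then the angle between $\Pi$ and $\Pi'$, and $\dist(0,\Pi)$, are at most $\eta$. Moreover, every segment in $B_1$ that crosses the slab $\{\dist(\cdot,\Pi')\le\eps\}$ and is transverse to $M_t$ meets $M_t$ an even number of times.
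\end{corollary}

\begin{proof}
Consider a sequence with $\eps_j\to0$ and $\Pi'=\{z=0\}$. By Lemma \ref{lem_two}, every point of $D_{1/2}\times\{0\}$ is a limit of midpoints of vertical chords. So the planes $\Pi_j$ subconverge to a plane $\Pi$. If $\psi$ is its angle with $\Pi'$, then \eqref{eq_sym} gives
\[
\dist(0,\Pi)+\tfrac12\sin\psi=\sup_{D_{1/2}\times\{0\}}\dist(\cdot,\Pi)\le\gamma\sin\psi .
\]
Thus $\Pi=\Pi'$. By homotopy invariance, the parity depends neither on the segment nor on $t$. It is even for large $j$ by Lemma \ref{lem_two} and Sard's theorem.
\end{proof}

From now on we write the midpoint and the center of a chord as
\[
X=(x,m),\qquad c_R=(y,\zeta),
\]
and $\psi$ denotes the angle between $e$ and $e_{n+1}$.

\begin{lemma}[good points]\label{lem_good}
There are sets $G_j\subset D_{1/2}\times(-1/2,0)$, whose complements have measure tending to zero, with the following property. Let $(y_j,t_j)\in G_j$, and let $(X_j,e_j,d_j)$ be nondegenerate chords of $M^j_{t_j}$ with $e_j\to e_{n+1}$ and $|x_j-y_j|=o(d_j)$. Then for large $j$ the entire flow over $D_{2d_j}(y_j)\times[t_j-d_j^2,t_j]$ consists of two graphs. After moving $(X_j,t_j)$ to the origin and rescaling by $1/d_j$, they converge smoothly to $z=\pm1$.
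\end{lemma}

\begin{proof}
Choose $\kappa_j\to0$ such that the mass in Lemma \ref{lem_two} is at most $\kappa_j^2$. Let $G_j$ be the set of $(y,t)$ such that
\[
\varpi_j\big(D_r(y)\times(t-r^2,t)\big)\le\kappa_jr^{n+2}\qquad\text{for all }r\le1/4 .
\]
By the parabolic maximal inequality, its complement has measure at most $C\kappa_j$.

Rescale as in the statement, and note that $d_j\to0$. Over every bounded subset of $\RR^n\times(-\infty,0)$, the integral of $1-\nu$ tends to zero, and the projected area measure tends to $2\,dy\,dt$. By (F1), any sequence of vertical translates of the rescaled flows subconverges to an integral Brakke flow with horizontal tangent planes. At almost every time, its first variation vanishes on vertical vector fields, because the tangent planes are horizontal. It also vanishes on horizontal vector fields, because $\HH$ is vertical. So the limit is a locally finite sum of horizontal hyperplanes. By Brakke's inequality, their multiplicities do not increase in time. By (F2), each limit of points of the flows lies on one of these hyperplanes, which is then present at all earlier times.

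The total multiplicity is at most two, even if we add up limits taken at diverging heights. The endpoints of the chords produce the hyperplanes $z=\pm1$ for all $t<0$. These therefore have multiplicity one, and there is no other limit point at any height. The assertion now follows from (F3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_improve}]
Consider a sequence of flows that satisfy the hypotheses with $\delta_j\le\eps_j\to0$. We show that the conclusion holds for large $j$, with $\theta$ and $C$ depending only on $n$. By Corollary \ref{cor_parity}, we can apply rigid motions that move the origin by $o(1)$, and enlarge $\eps_j\to0$, so that the mirror and the double plane are both $\{z=0\}$. This is harmless, since we only use the flows in $\overline B_{9/10}$, and all chords below have their endpoints in that ball. We drop the index $j$, and $o(1)$ refers to $j\to\infty$. Every chord satisfies
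\begin{equation}\label{eq_hyp}
|m|\le\delta+\gamma\sin\psi,\qquad |m|\le\eps,\qquad d\,|\cos\psi|\le\eps .
\end{equation}
Given $R$, put $s=R\,|e-e_{n+1}|\ge R\sin\psi$. Since $\zeta=m+\rho\cos\psi$ and $0\le\rho-R\le d^2/(2R)$, we have
\begin{equation}\label{eq_height}
2Rm-s^2\le 2R(\zeta-R)\le 2Rm-s^2+d^2,
\end{equation}
where the first inequality requires $\cos\psi\ge0$. Also, $|y-x|=\rho\sin\psi$.

\begin{claim}[tilted chords]\label{claim_tilt}
Let $\gamma_1\in(0,\gamma)$. For large $j$, all chords with $|x|\le3/4$ and $t\ge-3/4$ satisfy $|m|\le\delta+2\gamma_1\sin\psi$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_tilt}]
For $|y_1|\le4/5$ and $t_1\in[-3/4,0)$, put
\[
\Gamma(y,t)=\gamma_1^2+\frac{|y-y_1|^2}{4n}+t_1-t,\qquad
F=\zeta-R-\delta-\frac{\Gamma(y,t)}{2R}.
\]
We show that $F(c_R,t)\le0$ for all $R\ge10$ and all chords with $t\in[-9/10,t_1]$.

If $F>0$, then \eqref{eq_hyp} and \eqref{eq_height} give
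\[
0<2RF\le2\gamma s-s^2+d^2-\Gamma .
\]
Hence $s\le2\gamma+d\le2$. So $|e-e_{n+1}|\le1/5$, and therefore $d\le2\eps$. It follows that $s\le3\gamma$ and $\Gamma\le2\gamma^2$, so that $|x|\le0.85$ and $t\ge-0.8$. Thus the chord stays away from the boundary of our region. It also follows that $F\le\gamma^2/R$. Finally $R\ne10$, because $2RF\le 2R\eps+4\eps^2-\gamma_1^2$.

Consequently, if $F$ is positive somewhere, it attains its maximum over all chords and radii at some $R\in(10,\infty)$, some center $c_0$ and some time $t_0$. Fix this $R$. At every maximizing chord the derivative in $R$ vanishes. With $\omega=(-\nabla\Gamma/(2R),1)$, this says
\[
\frac R\rho\,\omega\cdot e=1-\frac{\Gamma}{2R^2}.
\]
Since $|\omega|\ge1$, we infer that $0<\cos\vartheta\le1-(\Gamma-d^2)/(2R^2)$. So $R^2\sin^2\vartheta\ge(\gamma_1^2-d^2)/2$, and thus $\sigma=1-o(1)$. Now apply Theorem \ref{thm_max} to $F-|c-c_0|^4-(t-t_0)^2$. Since $-\frac1{4nR}\le D^2F\le0$, it yields
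\[
\frac1{2R}\ge-\frac1{4R}+\frac\sigma R\Big(1-\frac\Gamma{2R^2}\Big).
\]
This is false for large $j$. Hence $F\le0$.

Now take a chord as in the claim, oriented so that $\cos\psi\ge0$. If $\psi=0$ or $|e-e_{n+1}|\ge\gamma_1/10$, the assertion follows from \eqref{eq_hyp}. Otherwise choose $R\ge 10$ such that $s=\gamma_1$, and let $(y_1,t_1)=(y,t)$. Then $F\le0$ and \eqref{eq_height} give $m-\delta\le\gamma_1^2/R\le2\gamma_1\sin\psi$. Replacing $z$ by $-z$ gives the lower bound.
\end{proof}

Let $\ZZ$ be the set of chords with $|x|\le3/4$ and $t\ge-3/4$. By the claim, there are numbers $K=K_j\to0$ with $K\ge\sqrt\eps$ such that
\begin{equation}\label{eq_K}
|m|\le\delta+K\sin\psi\qquad\text{on }\ZZ .
\end{equation}
We now fix the radius, and normalize the height of the center:
\[
R=\frac K\delta\to\infty,\qquad h=\frac{\zeta-R}\delta .
\]
By \eqref{eq_height} and \eqref{eq_K}, $2Kh\le2K+2Ks-s^2+d^2$. If $h\ge-3$, this gives first $s\le2$, then $\psi=o(1)$, and then
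\begin{equation}\label{eq_small}
d\le2\eps\le2K^2,\qquad h\le2,\qquad |y-x|\le2s\le C\sqrt K .
\end{equation}

Fix a large number $a$; the terms $o(1)$ may depend on it. On $D_{1/2}\times(-1/2,0)$ define
\[
U(y_0,t)=\max\Big\{-2,\ \max\Big(h-\frac a2|y-y_0|^2\Big)\Big\},
\]
where the inner maximum is over the chords in $\ZZ$ at time $t$. Then $|U|\le2$, $|\nabla U|\le3\sqrt a$, and $D^2U\ge-a$. By \eqref{eq_small}, the chords that matter stay away from the boundary of $\ZZ$. If we follow the endpoints of a chord along the flow, its center is a smooth function of $t$. For fixed $j$, its second derivative is locally bounded independently of the chord, also as $d\to0$. So $U$ is locally semiconvex in $(y_0,t)$, and hence twice differentiable almost everywhere. Let $S$ be its pointwise spatial Hessian, and let $S_-$ be the negative part of $S$, so that $0\le S_-\le a$.

\begin{claim}[subsolution]\label{claim_sub}
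At almost every point,
\begin{equation}\label{eq_sub}
\partial_tU\le\tr S-\frac{|S_-|^2}a-\frac\sigma{2K}+o(1).
\end{equation}
Where $U>-2$, the number $\sigma$ belongs to some maximizing chord and to $\omega=(-\delta\nabla U,1)$. Where $U=-2$, we set $\sigma=0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_sub}]
Let $U$ be twice differentiable at $(y_0,t_0)$. If $U=-2$ there, the point is a minimum and \eqref{eq_sub} is clear. Otherwise all maximizing chords have $y=\bar y:=y_0+\nabla U/a$, and hence the same center. Let $q$ be the second order Taylor polynomial of $U$ plus $\delta(|y-y_0|^2+(t-t_0)^2)$. Set
\[
\varphi(y,t)=q(y',t)+\frac a2|y-y'|^2,\qquad\text{where}\quad y'=y_0+\Big(I+\frac{S_-}a\Big)(y-\bar y).
\]
All chords satisfy $h\le U(y',t)+\frac a2|y-y'|^2$. So $h\le\varphi(y,t)$ for $(y,t)$ near $(\bar y,t_0)$, with equality exactly at the maximizing chords. At $(\bar y,t_0)$ we have $\nabla\varphi=\nabla U$ and $\partial_t\varphi=\partial_tU$. Up to an error in $[0,8\delta]$, an eigenvalue $\mu\ge0$ of $S$ is also an eigenvalue of $D^2\varphi$, while an eigenvalue $\mu<0$ is replaced by
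\[
\mu\Big(1+\frac{|\mu|}a\Big)^2+\frac{\mu^2}a\ \in\ \Big[-4a,\ \mu-\frac{\mu^2}a\Big].
\]
Apply Theorem \ref{thm_max} to $F=\zeta-R-\delta\varphi(y,t)$ and divide by $-\delta$. The result is
\[
\partial_t\varphi\le\Delta\varphi-\frac{\delta^2D^2\varphi(\nabla\varphi,\nabla\varphi)}{|\omega|^2}
-\sigma\Big(\frac{\omega\cdot e}{\delta\rho}+D^2\varphi(\pi v,\pi v)\Big).
\]
Since $D^2\varphi\ge-4a$ and $\omega\cdot e/(\delta\rho)=(1+o(1))/K$, this gives \eqref{eq_sub}.
\end{proof}

The singular part of $D^2U$ is nonnegative, so $\partial_tU\le\Delta U+o(1)$ in the sense of distributions. Integrate \eqref{eq_sub} against a cutoff function that equals one on $Q'=D_{1/3}\times(-1/3,0)$, and integrate by parts using $|U|\le2$. Since $|D^2U|\le\Delta U+2\tr S_-$ as measures, we get
\begin{equation}\label{eq_integral}
\int_{Q'}\big(\tr S-\partial_tU+1\big)\le C,\qquad\int_{Q'}|S_-|^2\le Ca,\qquad |D^2U|(Q')\le C\sqrt a .
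\end{equation}

Where $N_j(y,t)=2$, let $\alpha(y,t)$ be the average height of the two points over $y$. Elsewhere let $\alpha=0$. By \eqref{eq_hyp}, $|\alpha|\le\delta$. Put $Q=D_{1/4}\times(-1/4,0)$.

\begin{claim}[comparison with the midpoints]\label{claim_L1}
$\int_Q|U-\alpha/\delta|\le Ca^{-1/4}+o(1)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim_L1}]
Where $N_j=2$, the vertical chord shows that $U\ge\alpha/\delta\ge-1$. By Lemma \ref{lem_two}, it thus suffices to bound $\int_Q(U-\alpha/\delta)$ from above.

By \eqref{eq_sub}, \eqref{eq_integral} and the maximal inequality, there is a set $E\subset Q$ with $|Q\setminus E|\le Ca^{-1/4}+o(1)$ on which the following hold:
\begin{itemize}
\item $U>-2$, and some maximizing chord has $\sigma\le\sqrt K$;
\item the maximal function of $|D^2U(\cdot,t)|$, restricted to $D_{1/3}$, is at most $a^{3/4}$.
\end{itemize}
On each time slice of $E$ define
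\[
T(y_0)=y_0+\frac{\nabla U}a+\frac{K\,\nabla U}{\sqrt{1+\delta^2|\nabla U|^2}} .
\]
We have $|T-\mathrm{id}|\le Ca^{-1/2}$. By (F5), after discarding a null set, $T-\mathrm{id}$ has Lipschitz constant at most $Ca^{-1/4}$. So $T$ is injective and distorts measure by a factor $1+O(a^{-1/4})$. After removing from $E$ a set of measure $o(1)$, we may assume that $(T(y_0),t)\in G_j$ on $E$.

Let $(y_0,t)\in E$, and consider a maximizing chord with $\sigma\le\sqrt K$. It is nondegenerate, and $R\sin\vartheta=o(d)$. Since $x=\pi(c_R-\rho e)$ and $T=\pi(c_R-R\omega/|\omega|)$, we obtain
\[
|x-T|\le(\rho-R)+2R\sin\vartheta=o(d),\qquad
\sin\psi\le\delta|\nabla U|+\sin\vartheta\le C\sqrt a\,\delta .
\]
Lemma \ref{lem_good} now applies. It does so uniformly on $E$, since it holds for every sequence of such points. So over $D_{2d}(T)\times[t-d^2,t]$ the flow consists of two graphs $u_+>u_-$, and $2\alpha=u_++u_-$ there. Both $u_+$ and $-u_-$ solve the graphical mean curvature flow equation. Hence $\alpha$ solves a homogeneous linear parabolic equation whose coefficients, after rescaling by $1/d$, are smoothly close to those of the heat equation. Since $|\alpha|\le\delta$, interior estimates give $|\nabla\alpha(\cdot,t)|\le C\delta/d$ on $D_d(T)$. Therefore
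\[
m=\alpha(x,t)+O(d\sin\psi)=\alpha(T,t)+o(\delta).
\]
By \eqref{eq_height} and \eqref{eq_small}, it follows that
\[
U(y_0,t)\le h\le\frac m\delta+\frac{d^2}{2K}\le\frac{\alpha(T(y_0),t)}\delta+o(1).
\]
Integrate over $E$ and change variables. The image of $E$ differs from $Q$ by a set of measure at most $Ca^{-1/4}+o(1)$, and $U$ and $\alpha/\delta$ are bounded. This proves the claim.
\end{proof}

We can now finish the proof. Fix a smooth $\chi\ge0$ that vanishes near the parabolic boundary of $Q$ and equals one on $D_{1/5}\times[-1/5,0]$. For $Y\in D_{1/6}\times[-1/6,0]$, let $\Phi_Y$ be the backward heat kernel on $\RR^n$ with pole $Y$, extended by zero to later times. Put
\[
k_Y=(\partial_t\chi+\Delta\chi)\Phi_Y+2\nabla\chi\cdot\nabla\Phi_Y,\qquad
f(Y)=\frac1\delta\int_Q\alpha\,k_Y .
\]
The kernel is supported at a definite distance from the pole, so $|k_Y|\le C$ and $\|f\|_{C^2}\le C$. Testing $\partial_tU\le\Delta U+o(1)$ with $\chi\Phi_Y$ and using Claim \ref{claim_L1}, we find at negative times
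\[
U(Y)\le\int_QU\,k_Y+o(1)\le f(Y)+Ca^{-1/4}+o(1).
\]
Now $h\le U(y,t)$, and neither $h$ nor $f$ depends on $a$. Hence $h\le f(y,t)+o(1)$ for all chords in $\ZZ$ with $(y,t)\in D_{1/6}\times[-1/6,0)$.

Let $\ell(x)=f(0,0)+\nabla f(0,0)\cdot x$ and $\widetilde\Pi=\{z=\delta\ell(x)\}$. Choose $\theta=\theta(n)<1/20$ so that $|f-\ell|\le\frac12\theta^{3/2}$ on $D_{2\theta}\times[-\theta^2,0]$. Consider a chord with $|x|<2\theta$ and $t>-\theta^2$, oriented so that $\cos\psi\ge0$, and let $A$ be a large constant.

If $\sin\psi\le A\delta$, then $s\le2AK$. So $|y-x|=o(1)$, and \eqref{eq_height} gives
\[
m/\delta\le h+2A^2K\le f(x,t)+o(1).
\]
Replacing $z$ by $-z$ changes the signs of $m$, $\alpha$ and $f$, so the opposite inequality holds as well. Thus $\dist(X,\widetilde\Pi)\le\theta^{3/2}\delta$ for large $j$.

If $\sin\psi\ge A\delta$, then the angle $\widetilde\psi$ between $e$ and the normal of $\widetilde\Pi$ satisfies $\sin\widetilde\psi\ge\frac12\sin\psi$. By \eqref{eq_K},
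\[
\dist(X,\widetilde\Pi)\le C\delta+K\sin\psi\le\Big(\frac CA+K\Big)\sin\psi\le\theta\gamma\sin\widetilde\psi,
\]
provided that $A=A(n)$ and $j$ are large. Together, the two cases show that the flow is $\theta^{1/2}\delta$-symmetric about $\widetilde\Pi$ in $P_\theta$.
\end{proof}

Iterating the proposition gives the following more precise form of Theorem \ref{thm_local}. The statement in the introduction follows by choosing $k$ with $\theta^{k+1}<r\le\theta^k$.

\begin{theorem}[Local symmetry]\label{thm_local_precise}
There are $\eps>0$ and $C<\infty$, depending only on $n$, with the following property. Let $0\le l\le\infty$ and $r_k=\theta^k$. Suppose that a smooth flow is $\eps$-close to some double plane in $P_{r_k}$ for each integer $0\le k\le l$. Then there is a hyperplane $\Pi$ such that for each of these $k$:
\begin{enumerate}[\upshape (a)]
\item $\dist(0,\Pi)\le Cr_k$, and the flow is $Cr_k^{1/2}$-symmetric about $\Pi$ in $P_{r_k}$;
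\item for $t\in(-r_k^2,0)$, the mirror image of $M_t\cap B_{r_k/2}$ lies within distance $Cr_k^{3/2}$ of $M_t$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\eps$ be small enough for Proposition \ref{prop_improve}, and for Corollary \ref{cor_parity} with $\eta=1/10$. The flow is $\eps$-symmetric in $P_1$. By induction, it is $\eps r_k^{1/2}$-symmetric about some $\Pi_k$ in $P_{r_k}$, and $\dist(0,\Pi_k)\le r_k$. Consecutive planes differ by at most $Cr_k^{1/2}$ in angle, and by at most $Cr_k^{3/2}$ within $B_{r_k}$. Let $\Pi=\Pi_l$, or $\Pi=\lim\Pi_k$ if $l=\infty$. Summing the differences gives (a).

For bounded $k$, (b) holds trivially once $C$ is large. For large $k$, Corollary \ref{cor_parity} applies to $\Pi$ in $P_{r_k}$. Let $p\in M_t\cap B_{r_k/2}$. The line through $p$ perpendicular to $\Pi$ crosses the slab inside $B_{r_k}$. By parity, it is tangent to $M_t$ at $p$, or it meets $M_t\cap B_{r_k}$ again. In both cases $p$ is an endpoint of a chord with $\psi=0$, and (b) follows from (a).
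\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_unique}]
Center the flow at the singular point. By (F1) and (F2), it is $o(1)$-close to a double plane $\Pi'(r)$ in $P_r$ as $r\to0$. After rescaling, Theorem \ref{thm_local_precise} applies with $l=\infty$. By Corollary \ref{cor_parity}, $\Pi'(r_k)\to\Pi$. Every scale is comparable to some $r_k$, so every tangent flow is the double plane $\Pi$.
\end{proof}

\section{Moving spheres for ancient flows}\label{sec_ancient}

In this section we send the outer scale to infinity. The constant $\eps$ is the one from Theorem \ref{thm_local_precise}.

\begin{proposition}[symmetry and smoothness in the limit]\label{prop_limit}
Let $\MM^i$ be smooth flows that converge to a Brakke flow $\MM$ on $\RR^{n+1}\times(-\infty,0)$. Suppose that for each $k\ge0$ and all sufficiently large $i$, the flow $\MM^i$ is $\eps$-close to a double plane in $P_{\theta^{-k}}$. Then conclusions {\upshape(i)} and {\upshape(ii)} of Theorem \ref{thm_main} hold for some hyperplane $\Pi$. Moreover, along a subsequence, $\MM^i$ is $o(1)$-symmetric about $\Pi$ in each $P_{\theta^{-k}}$.
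\end{proposition}

\begin{proof}
Apply Theorem \ref{thm_local_precise} to $\MM^i$, rescaled so that the outer scale is $\theta^{-l_i}$ and the inner scale is $1$, where $l_i\to\infty$ slowly. The resulting planes stay at bounded distance from the origin, so they subconverge to a plane $\Pi$. Fix $r=\theta^{-k}$. By (a), $\MM^i$ is $o(1)$-symmetric about $\Pi$ in $P_r$. By (b) and (F2), the support of $\MM$ is symmetric about $\Pi$.

Choose coordinates with $\Pi=\{z=0\}$. Let $Y$ be a point of the support with $z\neq0$, and take $r$ so large that $Y\in P_r$. By \eqref{eq_sym}, for large $i$ all chords of $\MM^i$ in a fixed neighborhood of $Y$ have $\sin\psi$ bounded below. For degenerate chords, this is a positive lower bound for $\nu$. For nondegenerate chords, it implies that each vertical line meets $M^i_t$ at most once in that neighborhood. By (F4), the convergence is smooth and of multiplicity one near $Y$, and $\nu>0$ in the limit.

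Two points of the limit on the same vertical line, at the same time, are limits of the endpoints of chords with $\sin\psi\to0$. So their midpoint lies on $\Pi$. Hence the flow is a graph on each side of $\Pi$. Finally, away from $\Pi$ the measures $\mu_t$ are determined by the support, so they are symmetric as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\MM$ be defined on $(-\infty,T)$, and let $\MM^i$ be smooth flows that converge to it. Fix $t_0<T$, and translate time so that $t_0=0$. By the hypothesis, (F1) and (F2), $\MM$ is $\eps(r)$-close to a double plane $\Pi'(r)$ in $P_r$, where $\eps(r)\to0$ as $r\to\infty$. The height bound holds on the closure of $P_r$. After rescaling, $\eps(r)\le\eps/2$ for $r\ge1$. For fixed $r$, the flows $\MM^i$ are $(\eps(r)+o(1))$-close to the same double plane, by (F2) and dominated convergence.

Proposition \ref{prop_limit} now gives (i) and (ii) for $t<t_0$. By Corollary \ref{cor_parity}, the angle between $\Pi'(\theta^{-k})$ and $\Pi$ tends to zero. This gives (iii). It remains to check that $\Pi$ does not depend on $t_0$. By (iii), any two such mirrors are parallel. If they were distinct, an early time slice would be invariant under a translation perpendicular to them. This contradicts the height bound in $P_r$ for large $r$.
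\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_slab}]
Every tangent flow at $-\infty$ is an integral shrinker supported in the hyperplane parallel to the slab. By the constancy theorem, it is that hyperplane with an integer multiplicity. The multiplicity equals the Gaussian density at $-\infty$, so it is one or two. If it is one, the flow is a hyperplane by the equality case of the monotonicity formula. If it is two, Theorem \ref{thm_main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_shrinker}]
The flows $\sqrt{-t}\,\Sigma_j$ have uniformly bounded area ratios and converge to the static double plane. By (F2) and dominated convergence, they are $\eps$-close to it in $P_1$ for large $j$. By self-similarity, the same then holds in every $P_r$. For each such $j$, apply Proposition \ref{prop_limit} to the constant sequence.
\end{proof}

\end{document}
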